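# Cambrian lattices are Fukaya–Seidel categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be an irreducible finite Coxeter group with reflection representation $V$ and Coxeter number $h$. We prove that the derived category of every Cambrian lattice of type $W$ is the Fukaya–Seidel category of a generic polynomial of degree $2h+2$ on $V/W$. This was conjectured by Chapoton, and it includes the Tamari lattices.

## 1. Introduction

Let $W$ have rank $n$, degrees $d_1,\dots,d_n$ and $N=nh/2$ reflections. The quotient $V/W$ of the complexified reflection representation is an affine space with coordinates of weights $d_i$. A weighted homogeneous polynomial of degree $2h+2$ on $V/W$ with an isolated critical point has Milnor number
$$\prod_i\frac{2h+2-d_i}{d_i}=\prod_i\frac{h+d_i}{d_i}=\operatorname{Cat}(W).$$
This is also the size of Reading's Cambrian lattice $\operatorname{Camb}_c$, for any Coxeter element $c$. Chapoton [C] conjectured that this coincidence comes from an equivalence of categories.

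**Previous results.** Two consequences of the conjecture were known. The derived category of $\operatorname{Camb}_c$ is independent of $c$ in the Dynkin types (Ladkani [L], Goguet [Gog]). It is fractionally Calabi–Yau of the predicted dimension, by Rognerud [Ro] for Tamari lattices and by Kleinau [K] in general, with a computer check for $H_3$ and $H_4$.

For a different family, the lattices of order ideals of a rectangle, an equivalence with a Fukaya–Seidel category follows from work of Gottesman [Got] and Di Dedda [D]. Pan [P] realizes categories attached to Dyck lattices as admissible subcategories of Fukaya–Seidel categories. To my knowledge the conjecture was open for the Tamari family. Chapoton remarks that even the predicted Coxeter polynomial had not been established there for all $n$.

**Theorem 1.1.** *Let $W$ be an irreducible finite Coxeter group, $c$ a Coxeter element and $k$ a field. There exist weighted homogeneous polynomials $f$ of degree $2h+2$ on $V/W$ with an isolated critical point. For every such $f$,*
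$$D^b(k\operatorname{Camb}_c)\simeq \operatorname{FS}(V/W,f).$$

**Corollary 1.2.**

1. *Let $\zeta=e^{2\pi i/(2h+2)}$ and $\sum_j m_jq^j=\prod_i(1-q^{h+d_i})/(1-q^{d_i})$. The Serre functor acts on $K_0(k\operatorname{Camb}_c)$ with characteristic polynomial $\prod_j(t-\zeta^{j-N})^{m_j}$.*
2. *Every Cambrian lattice of type $B_n$ is derived equivalent to the lattice of order ideals of the $n\times n$ square.*

**Method.** There is a distinguished equivariant polynomial map $\Theta:V\to V$ of degree $h+1$. We take $f=(\Theta,\Theta)$. Sections 2–5 show that the real locus $\Theta^{-1}(V_{\mathbb R})$ is a complex of simplicial cones in which each Cambrian fan sits convexly. Each cone has a dual Lagrangian plane, which is affine in the coordinates $\Theta$. Sections 6–8 compute the Floer theory of these planes by Euclidean geometry.

Several earlier ideas motivated this construction. The three-term mutations and the rotation used below are geometric counterparts of Kleinau's 2-cluster combinatorics. Equivariant maps of degree $h+1$ are central to [ARR], and a braid action with cycles of lengths 2 and 3 appears in [GG]. Treating $\Theta$ as a central charge is suggested by [BQS, I]. The results we quote, on multiarrangements, Coxeter–Catalan combinatorics and the foundations of Floer theory, are stated where they are used.

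**Notation.** We write $V=V_{\mathbb R}\otimes\mathbb C$, with invariant bilinear form $(\,,)$. Roots are unit vectors, regarded as linear forms. A *flat* is an intersection of mirrors, and $V^{\rm reg}$ is the complement of the mirrors. The open fundamental chamber $C$ has rays $\omega_s$, $s\in S$. A *panel* is a codimension one face of a chamber. We order $W$ by right weak order, write $\mathbf w$ for the positive lift of $w$ to the Artin group, and put $s^*=w_0sw_0$. For reducible groups, all constructions are made factor by factor, each factor with its own $h$.

## 2. The map $\Theta$

Let $D^m$ be the module of polynomial maps $G:V\to V$ such that $\alpha^m$ divides $\alpha\circ G$ for every root $\alpha$. Terao [T] and Yoshinaga [Y] prove the following for irreducible $W$.

- $D^3$ vanishes in degrees below $h+1$. In degree $h+1$ it is spanned by a real $W$-equivariant map $\Theta$.
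- The partial derivatives of $\Theta$ form a basis of $D^2$, and $\det d\Theta$ is a nonzero multiple of $\prod_{\alpha>0}\alpha^2$.

In type $A$, for example, $\Theta_i-\Theta_j=\int_{z_j}^{z_i}\prod_l(t-z_l)\,dt$. In rank one, $\Theta(z)=z^3$.

Put $f=(\Theta,\Theta)$, and let $r_\theta$ be multiplication by $e^{i\theta/(h+1)}$. Then $\Theta r_\theta=e^{i\theta}\Theta$ and $fr_\theta=e^{2i\theta}f$.

**Lemma 2.1.** *Let $z\in V$ have stabilizer $W_z$, and let $X=V^{W_z}$.*

1. *$d\Theta_z$ vanishes on $X^\perp$ and is an automorphism of $X$.*
2. *$\Theta$ is finite, and is a covering over $V^{\rm reg}$.*
3. *On each flat, and on $V/W$, the function $f$ has no critical point other than $0$.*
4. *In suitable $W_z$-equivariant holomorphic coordinates on the source near $z$, we have $\Theta=\mathrm{id}_X\times\Theta_{W_z}$.*

*Proof.* Divisibility by $\alpha^3$ shows that the image of $d\Theta_z$ lies in $X$. By equivariance, $d\Theta_z$ kills $X^\perp$. For $v\in X$, the map $v\prod_{\alpha>0,\ \alpha(z)\ne0}\alpha^2$ lies in $D^2$, so $v$ is in the image of $d\Theta_z$. This proves (1).

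Euler's formula now gives $\Theta(z)\ne0$ for $z\ne0$, so $\Theta$ is finite. Its critical locus maps into the mirrors, which gives (2). The form is nondegenerate on $X$, so $df_z=2(\Theta(z),d\Theta_z\,\cdot\,)$ is nonzero on $X$ when $z\neq0$. This gives (3).

For (4), use the coordinates $v=\mathrm{pr}_X(\Theta-\Theta(z))$ and $u=(u_i)$, where the $u_i$ are the components in the irreducible summands of $X^\perp$. Then $\Theta-\Theta(z)=(v,G(v,u))$. Each homogeneous Taylor component of $G_i$ with respect to $u_i$ lies in the module $D^3$ of the $i$th factor. Hence
$$G_i^t(v,u)=t^{-h_i-1}G_i(tv,tu)$$
is holomorphic in $t$, and $G_i^0=c_i\Theta_i(u_i)$. The Jacobian of $G^t$ in $u$ is a unit times $\prod\alpha(u)^2$, also at $t=0$, so every $c_i\ne0$.

The germ $(t,v,u)\mapsto(t,v,G^t)$ is therefore finite, and it is unramified over the complement of the mirrors of $W_z$. The coverings it defines for small $t$ are thus equivariantly isomorphic. These isomorphisms extend across the mirrors by Riemann's extension theorem. Homogeneity of the $\Theta_i$ absorbs the constants and the rescaling. ∎

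## 3. The real locus

Put $\Lambda=\Theta^{-1}(V_{\mathbb R})$. A *chamber* of $\Lambda$ is a component of the preimage of an open Weyl chamber. Let $\mathcal P$ be the set of $W$-orbits of chambers, represented by the chambers over $C$.

The Artin group $\pi_1(V^{\rm reg}/W)$ acts on the right of $\mathcal P$ by monodromy. Our convention is that $\mathbf s$ turns $\alpha_s$ counterclockwise through a half turn.

Call a panel of $\Lambda$ *thick* if it lies in a mirror, and *thin* otherwise. By Lemma 2.1(4), the $\mathbf s$-cycle of $p\in\mathcal P$ has length 3 if the $s$-panel of $p$ is thick, and length 2 if it is thin.

Let $p$ be a chamber over a Weyl chamber $C'$, and let $p(x)$ be its point over $x\in C'$. The convex tube $V_{\mathbb R}+iC'$ lies in $V^{\rm reg}$. Let $\zeta_p$ be the branch of $\Theta^{-1}$ on this tube with $\zeta_p(ix)=r_{\pi/2}p(x)$. Since $\Theta$ is finite, $\zeta_p$ extends continuously to the closed tube. We call
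$$\Sigma_p=\zeta_p|_{V_{\mathbb R}}:V_{\mathbb R}\to\Lambda$$
the *apartment* of $p$. Following the arcs $e^{it}x$ gives $\Sigma_p(C')=p$ and $\Sigma_p(-C')=r_\pi p$. If $C'=C$, then $\Sigma_p(wC)$ represents $p\mathbf w$. In particular,
$$r_\pi p=p\mathbf w_0\quad\text{in }\mathcal P.\tag{3.1}$$

A *cell* is a component of $\Lambda\cap V^{\rm reg}$.

**Lemma 3.1.** *Let $W=I_2(m)$ with $m\ge3$. Every cell is either short, of angle $\pi/m$, or long, of angle $\pi-\pi/m$. Modulo its reflection, a thick panel bounds two short cells and one long cell.*

*If $p$ is short, one of the two galleries from $C$ to $-C$ in $\Sigma_p$ crosses only thick panels. On the other, exactly the first and last panels are thick. If $p$ lies in a long cell, the thick panels of $\Sigma_p$ form the two full lines bounding that cell.*

*Proof.* Take coordinates $(z,z')$ in which $V_{\mathbb R}$ is $z'=\bar z$. Put $a=m-1$ and $b=m+1$. The map
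$$\big(z(az^m+bz'^m),\ z'(bz^m+az'^m)\big)$$
is equivariant. It lies in $D^3$ because $a\sin bt-b\sin at$ vanishes to third order on $(\pi/m)\mathbb Z$. So it is $\Theta$.

It induces on $\mathbb P^1$ the map $g(r)=r(ar^m+b)/(br^m+a)$. The critical points of $g$ are the $m$th roots of unity. They are fixed and have local degree 3. Hence $\{|g|=1\}$ is a graph with $m$ vertices of valence 6, and each closed face maps homeomorphically onto a closed hemisphere. The graph is connected and contains the unit circle.

The face containing $0$ is invariant under the $m$th roots of unity, so it is an $m$-gon through all the vertices. It is not the whole unit disc, which contains poles of $g$. There is a symmetric $m$-gon around $\infty$. The sides of these two polygons and the arcs of the unit circle account for all the edges. The remaining faces are bigons, each bounded by one side and one arc. The sides give the short cells and the arcs give the long cells.

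The tube $V_{\mathbb R}+iC$ projects onto the two open hemispheres joined along the arc of $C$. Thus the two galleries in $\Sigma_p$ run around the two faces adjacent to the edge of $p$. The assertions follow. ∎

Consider a codimension two face of the Coxeter fan. Each mirror through it has two panels there. Call the two mirrors bounding the sector that contains $C$ *basic*. We shall use the following rule for a marking of panels as thick or thin.

> **(R)** At each codimension two face, the two panels of a basic mirror have the same mark. The two panels of a nonbasic mirror have different marks if and only if both basic mirrors are thick there.

The marking induced by $\Sigma_p$ satisfies (R). To see this, apply Lemma 2.1(4) at the image of a point of the face. If its stabilizer has rank 0 or 1, or is $A_1\times A_1$, the thick panels are exactly those in the mirrors of the stabilizer. Otherwise Lemma 3.1 applies.

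A wall of $C$ is basic at each of its codimension two faces. So a thick panel of $p$ extends to an entire thick mirror in $\Sigma_p$.

**Proposition 3.2.** *$\Theta$ maps each cell $K$ homeomorphically onto an open simplicial cone $Q$. The branches $\zeta_p$ for $p\subset K$ extend to a single branch $\zeta_K:V_{\mathbb R}+iQ\to V^{\rm reg}$. The group $W$ acts freely on the set of cells.*

*Proof.* We may assume that $W$ is irreducible.

*Convexity.* Suppose $p$ and $p'$ share a thin panel. The tube over their two Weyl chambers and the common panel meets just one mirror. The monodromy of $\zeta_p$ around that mirror is trivial, by thinness. So $\zeta_p$ and $\zeta_{p'}$ glue, and $\Sigma_p=\Sigma_{p'}$.

Thus all chambers of $K$ have the same apartment. In it, every boundary panel of $K$ extends to a thick mirror. The chambers of $K$ therefore correspond bijectively to the Weyl chambers in an open convex cone $Q$. By Bochner's tube theorem, the glued branches extend to $V_{\mathbb R}+iQ$. A holomorphic section of $\Theta$ avoids the critical locus, so the extension takes values in $V^{\rm reg}$. Hence $K=r_{-\pi/2}\zeta_K(iQ)$.

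An element of $W$ preserving $K$ fixes a point of the convex set $Q$. It then fixes a point of $K$, so it is trivial.

*Pointedness.* If $\overline Q$ contained a line $\mathbb Ry$, the continuous extension of $\zeta_K$ would be defined on $\mathbb Cy$. Continuity and finiteness would give $\zeta_K(e^{i\theta}y)=r_\theta\zeta_K(y)$. This is impossible at $\theta=2\pi$.

*The number of cells.* Let $\chi_c$ be the compactly supported Euler characteristic. For a flat $X$, both $X\cap V_{\mathbb R}$ and $X\setminus\{(Z,Z)=1\}$ have $\chi_c=(-1)^{\dim X}$. By Möbius inversion, $V_{\mathbb R}$ and $\{(Z,Z)\neq1\}$ meet each open stratum of the arrangement in sets with equal $\chi_c$. By Lemma 2.1(4), $\Theta|_{V^{\rm reg}}$ is a finite covering over each stratum. Hence
$$\chi_c(\Lambda\cap V^{\rm reg})=\chi_c(V^{\rm reg}\setminus f^{-1}(1)).$$
By Lemma 2.1(3), $f|_X$ has Milnor number $(2h+1)^{\dim X}$. So $\chi_c(X\setminus f^{-1}(1))=(-2h-1)^{\dim X}$. The right side above is therefore the characteristic polynomial $\prod_i(t-d_i+1)$ of the arrangement at $t=-2h-1$. The number of cells is thus $|W|\operatorname{Cat}^{(2)}(W)$, where
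$$\operatorname{Cat}^{(2)}(W)=\prod_i\frac{2h+d_i}{d_i}.$$
This number is extended multiplicatively to reducible groups.

*Simpliciality.* Call a ray of $\Lambda$ a *vertex* if its stabilizer has rank $n-1$. Every extreme ray of a cell is a vertex. Since $\Theta$ has degree $h+1$ on $\mathbb C\omega_s$, exactly $h+1$ vertices lie over the ray $\omega_s$. By Lemma 2.1(4), each lies on at most $|W_{S\setminus s}|\operatorname{Cat}^{(2)}(W_{S\setminus s})$ cells. So the number of pairs consisting of a cell and one of its extreme rays is at most
$$|W|(h+1)\sum_s\operatorname{Cat}^{(2)}(W_{S\setminus s})=n|W|\operatorname{Cat}^{(2)}(W).$$
The equality is the recursion of Fomin and Reading [FR, §8]. A pointed cone of dimension $n$ has at least $n$ extreme rays, so every cell has exactly $n$. ∎

By Lemma 2.1(4), the cells around a face with stabilizer $W'$ form a copy of $\Lambda(W')$, which we call the *link* of the face. The identification preserves angles and the cyclic order of the cells around each wall.

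## 4. Cambrian apartments

We use the following facts about $c$-sortable elements. For $J\subset S$, we give $W_J$ the Coxeter element obtained by restricting $c$.

**(C1)** $\operatorname{Camb}_c$ is the weak order on the $\operatorname{Cat}(W)$ sortable elements. The map $\pi_c$ taking $w$ to the largest sortable element below it is a lattice homomorphism. Its fibres, as unions of Weyl chambers, are the maximal cones of the simplicial *Cambrian fan* [R1, R2, RS1].

**(C2)** Marking as thick the panels in walls of this fan satisfies (R). Indeed, a lattice congruence treats the two panels of a basic mirror alike, and contracting either basic mirror contracts all the nonbasic panels. If neither is contracted, the star of the face is a rank two Cambrian fan [RS2, §9].

**(C3)** The rays are labelled by the almost positive roots, with $\omega_s$ labelled $-\alpha_s$. The cone of a sortable element has one ray for each $s$. Its label is the root crossed at the last $s$ in the sorting word, or $-\alpha_s$ if there is no $s$ [R1, RS1]. In particular, the star of $\omega_s$ is the Cambrian fan of $W_{S\setminus s}$, with the same labels. The chambers of prefixes of the sorting word of $w_0$, up to commutation, are maximal cones [HLT].

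**(C4)** The sorting words of the longest elements of $W$ and $W_J$ cross any two nonorthogonal positive roots of $W_J$ in the same order [RS2, §3].

### Slices and belts

Fix a bipartition $\epsilon:S\to\mathbb Z/2$ of the Coxeter graph. Let
$$\mathcal H=\{(s,j)\in S\times\mathbb Z: j\equiv\epsilon(s)\},$$
with the order generated by $(s,j)<(s,j+2)$ and by $(s,j)<(t,j+1)$ for adjacent $s,t$. It has automorphisms
$$\sigma(s,j)=(s^*,j+h),\qquad \Phi(s,j)=(s,j+2h+2).$$

A *slice* is a function $\xi:S\to\mathbb Z$ with graph in $\mathcal H$ and $|\xi(s)-\xi(t)|=1$ for adjacent $s,t$. We identify it with its graph. Its local minima are *sources* and its local maxima are *sinks*. Raising a source $s$ by 2 gives a slice $\xi^s$. Multiplying the generators in order of increasing height gives a Coxeter element $c(\xi)$, and every Coxeter element arises in this way. Write
$$[\xi,\eta]=\{(s,j)\in\mathcal H:\xi(s)\le j\le\eta(s)\}.$$

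Raising sources from $\xi$ to a slice $\eta\ge\xi$ spells a word, unique up to commutation. Its letters correspond to the elements of $[\xi,\eta-2]$.

The word from $\xi$ to $\sigma\xi$ represents $\mathbf w_0$. This is classical for bipartite $\xi$, and it follows in general from $\mathbf s\mathbf w_0=\mathbf w_0\mathbf s^*$. The word consists of nested subwords of $c(\xi)$, so it is the sorting word of $w_0$. Note that $\sigma\xi\ge\xi+2$.

By (C3), the rays of the $c(\xi)$-Cambrian fan are indexed by $[\xi,\sigma\xi]$. The element $(s,\xi(s))$ indexes $\omega_s$. Any other $(s,j)$ indexes the ray created by the letter $(s,j-2)$, which is labelled by the root crossed at that letter. The gallery may cross $\alpha_s^\perp$ first if $s$ is a source, and last if $s$ is a sink. Hence:

> **(4.1)** If $s$ is a source of $\xi$, the only ray in $\{\alpha_s>0\}$ is $(s,\xi(s))$. If $s$ is a sink, the only ray in $\{\alpha_s<0\}$ is $\sigma(s,\xi(s))$.

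A *belt* is a family $p_\xi\in\mathcal P$, indexed by the slices, such that for every source $s$ of $\xi$ we have $p_{\xi^s}=p_\xi\mathbf s$ and the $s$-panel of $p_\xi$ is thick.

One member determines the whole family through the first condition. Thickness need only be checked along a single word from $\xi$ to $\sigma\xi$. This is because commuting generators preserve each other's cycle lengths, and $\mathbf s\mathbf w_0=\mathbf w_0\mathbf s^*$.

**Lemma 4.1.** *Belts exist.*

*Proof.* Rank one is clear, so let $W$ be irreducible of rank at least two. Let $c_0,c_1$ be the products over the two parts $S_0,S_1$ of the bipartition. They act on the Coxeter plane $P$ as $I_2(h)$. The chamber $C$ meets $P$ in a dihedral chamber, whose rays have stabilizers $W_{S_0}$ and $W_{S_1}$.

Let $g(t)$ be the restriction of $\Theta$ to the unit circle of $P$, with the mirrors at $t\in(\pi/h)\mathbb Z$. It is a trigonometric polynomial of degree at most $h+1$, and $g(t+\pi)=(-1)^{h+1}g(t)$. By Lemma 2.1(1), $g'$ vanishes on $(\pi/h)\mathbb Z$. Therefore
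$$g'(t)=\sin(ht)\,(Ae^{it}+\bar Ae^{-it})$$
for some $A\in V$. Equivariance makes $A$ an eigenvector of $c_0c_1$ with eigenvalue $e^{\pm2\pi i/h}$, so $A\in P\otimes\mathbb C$. The constant term of $g$ is fixed by $c_0c_1$, so it vanishes. Thus $\Theta$ preserves $P$. Its restriction is equivariant and has zero transverse derivative along the mirrors, so it is a nonzero multiple of $\Theta_{I_2(h)}$.

Now run around the $h$-gon in the proof of Lemma 3.1. The short cells we meet lie in chambers of $\Lambda$ that differ alternately by $\mathbf c_0$ and $\mathbf c_1$. The points between them have stabilizers conjugate to $W_{S_0}$ and $W_{S_1}$. So every step of the bipartite word is thick. ∎

Fix any belt.

**Proposition 4.2.** *The thick panels of $\Sigma_{p_\xi}$ are exactly the panels in walls of the $c(\xi)$-Cambrian fan. Hence $\Sigma_{p_\xi}$ maps each open Cambrian cone onto a cell.*

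*Proof.* Both markings satisfy (R). We show that they agree on $\alpha^\perp$ by induction on the height of the positive root $\alpha$. Where $\alpha$ is nonbasic, both basic roots have smaller height. By (R), the markings therefore agree either on every panel of $\alpha^\perp$ or on none. They agree on the panel crossed by the sorting word of $w_0$. ∎

Let $\operatorname{vert}(s,j)$ be the $W$-orbit of the vertex of $p_\xi$ over $\omega_s$, for any slice $\xi$ through $(s,j)$. This does not depend on $\xi$, because two such slices are connected by moves at other generators.

**Lemma 4.3.** *The map $\operatorname{vert}$ induces a bijection from $\mathcal H/\Phi$ to the set of $W$-orbits of vertices. Let $a=(s,j)$ be a source of $\xi$, and put $a'=(s,j+2)$. The cells of $p_\xi$, $p_\xi\mathbf s$ and $p_\xi\mathbf s^2$ share a wall, and their remaining vertices are labelled $a$, $a'$ and $\sigma a'$.*

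*Proof.* The first two labels hold by definition. The third follows from (4.1) for the sink $s$ of $\xi^s$.

In the apartment of $p_{\sigma^{-1}\xi}$, the top chamber is $p_\xi$. The chamber $p_\xi\mathbf s^{-1}$ lies across the mirror of the source $s^*$ from it. By (4.1), its cell has remaining vertex $\sigma^{-1}a$. Since $p_\xi\mathbf s^{-1}=p_\xi\mathbf s^2$, the elements $\sigma^{-1}a$ and $\sigma a'=\Phi\sigma^{-1}a$ label the same orbit. So $\operatorname{vert}$ is $\Phi$-invariant.

By (3.1), $\operatorname{vert}\circ\,\sigma^2=r_{2\pi}\circ\operatorname{vert}$. The rotation $r_{2\pi}$ is transitive on the $h+1$ vertices over $\omega_s$. So $\operatorname{vert}$ is surjective, and both sets have $h+1$ elements for each $s$. ∎

## 5. Convexity of Cambrian apartments

The next theorem will determine all the Floer intersections we need.

**Theorem 5.1.** *Let $p=p_\xi$ and $c=c(\xi)$. If $u,v,w\in W$ satisfy $p\mathbf u\mathbf w=p\mathbf v$, then $uw=v$ and $\pi_c(u)\le\pi_c(v)$.*

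We first compare the order on $\mathcal H$ with the orders belonging to links.

**Lemma 5.2.** *Consider a face with link $\Lambda(W')$. There are a belt for $W'$ and a strictly increasing map $\iota:\mathcal H(W')\to\mathcal H(W)$, commuting with $\Phi$, such that the link vertex labelled $x$ comes from a vertex labelled $\iota(x)$.*

*Proof.* By taking links repeatedly, it suffices to treat a vertex $a=(s,j)$, with $W$ irreducible. Put $J=S\setminus s$. On $\mathcal H(W_J)$, the symbols $\sigma$ and $\Phi$ refer to $W_J$.

Choose a slice $\xi^-$ through $a$ in which $s$ is a sink. Raising all of $J$ by 2 gives another slice $\xi^+$ through $a$. The chambers at $a$, modulo $W_J$, form $\mathcal P(W_J)$. In this set $p_{\xi^-}$ and $p_{\xi^+}$ determine the same family, in which they are indexed by the restrictions $\xi_J^-$ and $\xi^+_J$. This family is a belt by Proposition 4.2, because the sorting word of the longest element of $W_J$ crosses only Cambrian walls.

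For $\xi=\xi^\pm$, the star of $\omega_s$ in the Cambrian fan gives a map
$$\iota_\xi:[\xi_J,\sigma\xi_J]\to[\xi,\sigma\xi]\setminus\{a\}$$
compatible with vertex labels. It is the identity on $\xi_J$ and preserves root labels. We check that it is increasing on each cover relation $x<y$.

- If both elements lie in $\xi_J$, this is clear.
- If neither does, their labels are nonorthogonal roots. Commutation moves cannot exchange such roots, so (C4) gives $\iota_\xi(x)<\iota_\xi(y)$.
- If only $x$ lies in $\xi_J$, then $y=(t,\xi(t)+2)$, and its root has $\alpha_t$ in its support. The letter creating $\iota_\xi(y)$ is therefore at least $(t,\xi(t))$. So $\iota_\xi(y)\ge y>x$.

Complex conjugation inverts the action of each Artin generator and reverses belts. The same argument thus gives an increasing map $[\sigma^{-1}\xi_J^-,\xi_J^-]\to[\sigma^{-1}\xi^-,\xi^-]$. Together with $\iota_{\xi^-}$, this defines $\iota$ on $[\sigma^{-1}\xi_J^-,\sigma\xi_J^-]$, which is a fundamental domain for $\Phi$. Extend it equivariantly.

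On $[\xi_J^+,\sigma\xi_J^+]$, the maps $\iota$ and $\iota_{\xi^+}$ agree modulo $\Phi$, by Lemma 4.3. The first takes values in $[\xi^-,\Phi\xi^-]$, and the second takes values strictly between these two slices. So they are equal. Up to $\Phi$, every cover relation lies in one of the three ranges we have considered. Hence $\iota$ is increasing. ∎

*Proof of Theorem 5.1.* Define the weakly increasing function
$$\operatorname{lev}(s,j)=\left\lfloor\frac{j-\xi(s)}{2h+2}\right\rfloor .$$
We assign a *cost* to each step $q\to q\mathbf s$ in $\mathcal P$. Thin steps cost 0. A thick step replaces one vertex of a cell by another. Lemma 5.2, applied to the wall, shows that these vertices have labels $x,x'$ with $x<x'<\Phi x$. The cost is $\operatorname{lev}(x')-\operatorname{lev}(x)$. It is nonnegative, and the same lemma shows that the three steps of a 3-cycle have total cost 1.

We claim that the two sides of a braid relation, applied to any chamber, have equal cost. Consider the stabilizer of a point in the corresponding codimension two face of the chamber. If it has rank 0, every step is thin. If it has rank 1, both galleries make the same single thick crossing. If it is $A_1\times A_1$, they make the same two replacements in opposite orders.

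If it is $I_2(m)$ with $m\ge3$, use Lemma 5.2 and identify $\mathcal H(I_2(m))$ with $\mathbb Z$. By Lemma 4.3, the neighbours of the vertex $j$ are $j-1$, $j+1$ and $j+m+1$, in cyclic order. Up to translation the initial cell is $\{0,1\}$ or $\{0,m+1\}$. By Lemma 3.1, the two galleries in the first case are
$$\{0,1\}\to\{1,2\}\to\dots\to\{m,m+1\},\qquad \{0,1\}\to\{0,m+1\}\to\{m,m+1\}.$$
In the second case they are
$$\{0,m+1\}\to\{m,m+1\}\to\{m,2m+1\},\qquad \{0,m+1\}\to\{0,2m+1\}\to\{m,2m+1\}.$$
Each step increases one entry by less than $2m+2$. So the cost telescopes to the change in $\sum\operatorname{lev}\circ\,\iota$, and the claim follows.

The word from $\xi$ to $\xi+2h$ represents $\mathbf w_0^2$ and costs 0 when applied to $p$. For $u,w\in W$, the braid $\mathbf u\mathbf w$ is a left divisor of $\mathbf w_0^2$. Hence *every step of every path $p\mathbf u\mathbf w$ costs 0*.

Now induct on the length of $w$. Suppose $w=e$. Then the Cambrian cones of $u$ and $v$ have the same vertex labels modulo $\Phi$. Since $[\xi,\sigma\xi]$ embeds in $\mathcal H/\Phi$, the cones coincide. So $vu^{-1}$ preserves a cell, and $u=v$.

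Otherwise write $w=w's$ with $w'<w$, so that $p\mathbf u\mathbf w'=p\mathbf v\mathbf s^{-1}$. Put $v'=vs$. If $v'<v$, or if the panel between $v$ and $v'$ is thin, then $p\mathbf v\mathbf s^{-1}=p\mathbf v'$ and $\pi_c(v')\le\pi_c(v)$. The inductive hypothesis then applies. In the remaining case,
$$p\mathbf v\to p\mathbf v'\to p\mathbf v'\mathbf s=p\mathbf u\mathbf w'\to p\mathbf u\mathbf w$$
is a 3-cycle all of whose steps cost 0. This is impossible. ∎

Put $\mathsf n(q,q')=\#\{w\in W:q\mathbf w=q'\}$. Theorem 5.1 gives
$$\mathsf n(p\mathbf u,p\mathbf v)=\begin{cases}1&\text{if }u\le v,\\0&\text{if }\pi_c(u)\not\le\pi_c(v).\end{cases}\tag{5.1}$$

## 6. The Fukaya–Seidel category

From now on $W$ is irreducible and $Y=V/W$. We use the standard partially wrapped model [GPS1, GPS2].

Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $Y$, invariant under the circle action $r_\theta$. It increases strictly along the orbits of real dilations. Let $B$ be a sublevel set with Liouville form $\lambda=-\frac14d\rho\circ J$, and let $\widehat B$ be its completion. For small $\delta>0$, the Milnor page $M=\partial B\cap f^{-1}([\delta,\infty))$ is a Liouville hypersurface. Then
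$$\operatorname{FS}(Y,f)=\operatorname{Perf}\mathcal W(\widehat B,M).$$

The pair $(B,M)$ is that of the Lefschetz fibration given by a Morsification of $f$. Its $\operatorname{Cat}(W)$ thimbles form a full exceptional collection [GPS2], so this is Seidel's derived category [S]. Deformations of the pair induce equivalences. The admissible $\rho$ form a convex set. The polynomials of degree $2h+2$ with an isolated critical point form a Zariski open, hence connected, set. So the category is independent of both choices, and we keep $f=(\Theta,\Theta)$.

Call an exact cylindrical Lagrangian brane *admissible* if its boundary avoids $f^{-1}([0,\infty))$. On its boundary, $\varphi=\arg f$ then takes values in $(0,2\pi)$. Thimbles can be chosen admissible. Write $L\succ L'$ if $\min_{\partial L}\varphi>\max_{\partial L'}\varphi$. The following facts are well known; the second is due to Kontsevich and Seidel.

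**Lemma 6.1.** *Let $L,L'$ be admissible.*

1. *If $L\succ L'$, the map $HF^*(L,L')\to\operatorname{Hom}^*_{\operatorname{FS}}(L,L')$ is an isomorphism.*
2. *The Serre functor sends $L$ to a shift of $r_\pi L$.*

*Proof.* Rescale $\lambda|_{\partial B}$ to the contact form $\kappa$ whose Reeb flow is $r_\theta$. The complement of the closed page is $(0,2\pi)\times M^\circ$, where $M^\circ$ is the open page. There $\kappa=\frac12d\varphi+\beta$ with $\beta=\kappa|_{M^\circ}$.

Let $\nu$ be the Liouville field of $\beta$. On the contact hyperplanes, $\beta=\frac12d\log|f|\circ J$. Projecting $\nu$ to them along the Reeb field gives $d\kappa(\nu,J\nu)=-\frac12d\log|f|(\nu)$. Thus $-\nu$ increases $|f|$, strictly so where $|f|\le\delta$.

The field $(2\pi-\varphi)\partial_\varphi-\nu$ is therefore a positive, forward complete contact field. Its flow takes $\partial L$ out of every compact subset of $\partial B\setminus M$, so it is a cofinal wrapping [GPS1, §3; GPS2, §2]. It never carries $\partial L$ across $\partial L'$, so all the continuation maps are isomorphisms. This proves (1).

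Using this flow and rotation, we can move an admissible boundary into any thin sector. Place $\partial L$ just below $\varphi=2\pi$, and rotate $L$ slightly to $L^+$, with boundary just above $\varphi=0$. Then $L^+\cong r_\pi L$ in $\operatorname{FS}$. For a thimble $T$ with $L\succ T\succ L^+$, the continuation element in $HF(L^+,L)$ induces an isomorphism $HF(L,T)\cong HF(L^+,T)$. Under Poincaré duality, that element is a functional on $HF(L,L^+)$. The pairing
$$HF(T,L^+)\otimes HF(L,T)\to HF(L,L^+)\to k$$
is then the Poincaré pairing, so it is perfect. Since thimbles generate, (1) and Yoneda's lemma give (2). ∎

## 7. Lagrangian planes and polygons

### The objects

The function $|\Theta|^2$ descends to a continuous plurisubharmonic function on $Y$. Away from the discriminant it defines a flat Kähler form. For a cell $K$, a point $x\in Q=\Theta(K)$ and $\theta\in(0,\pi)$, define the *leaf*
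$$\ell(K,x,\theta)=r_\theta\zeta_K(V_{\mathbb R}+ix)\subset V^{\rm reg}.$$
It is Lagrangian for this form. We now make it conical at infinity.

Choose a large $R$ and a smooth function $a$ with $a=1$ on $[0,R]$, $a(t)=t/2R$ for $t\ge3R$, and $0\le a'\le1/R$. Put $\psi_x(y)=a(|y|)(x,y)$. Replace $V_{\mathbb R}+ix$ by the Lagrangian graph
$$Z(y)=y+i\nabla\psi_x(y)=(1+ib)y+iax,\qquad b=a'(|y|)\frac{(x,y)}{|y|}=O(1/R).$$
With $\gamma=\arctan b$, the imaginary part of $e^{-i\gamma}Z$ is a positive multiple of $x$. So $y\mapsto r_{\theta+\gamma}\zeta_K(e^{-i\gamma}Z(y))$ lifts $e^{i\theta}Z$ to $V^{\rm reg}$.

This plane embeds in $Y$. Suppose $w$ maps one of its points to another. Then $\nabla\psi_d(y)=0$ for $d=wx-x$ and some $y$. Pairing with $d$ gives $a|d|^2+a'(d,y)^2/|y|=0$, so $d=0$. Now the plane and its $w$-translate are intersecting lifts of the same graph, so they coincide. Hence $w$ fixes the regular point over $y=0$, and $w=e$.

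We use only finitely many such planes and finitely many compact isotopies between them. Take $R$ large for all of these. Then choose $R'$ so large that they are conical near and beyond $|\Theta|^2=R'$.

We next choose $\rho$. Mollify $|\Theta|^2$ on $Y\cong\mathbb C^n$ with a radial kernel, and add a small multiple of the squared norm. Glue the result to $|\Theta|^2$ using a circle invariant cutoff with compact support off the discriminant. For a small enough perturbation, this gives a smooth strictly plurisubharmonic $\rho\ge|\Theta|^2$ that equals $|\Theta|^2$ near the relevant compact parts of our planes. Put $B=\{\rho\le R'\}$.

On the boundary of each plane, $\varphi=2\theta+O(1/R)$. So the planes are admissible, and $\succ$ orders them by $\theta$. They are contractible, so they carry brane structures, unique up to shift. Varying $(x,\theta)\in Q\times(0,\pi)$ gives isotopies that avoid the stop. We obtain objects
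$$L_q\in\operatorname{FS}(Y,f)\qquad(q\in\mathcal P),$$
defined up to shift and depending only on the cell of $q$. By (3.1) and Lemma 6.1, the Serre functor satisfies
$$\mathbb S L_q\cong L_{q\mathbf w_0}\quad\text{up to shift}.\tag{7.1}$$

**Lemma 7.1.** *Let $q,q'$ be chambers over $C$, let $x,x'\in C$, and let $\theta>\theta'$. The corresponding planes in $Y$ meet transversally, with one point for each $w\in W$ such that $q\mathbf w=q'$.*

*Proof.* We have $Z(y)=y+O(1+|y|/R)$ and $0<\theta-\theta'<\pi$. So all intersections lie in a region bounded independently of $R$, where the planes agree with the leaves.

For each $w$, the spaces $e^{i\theta}(V_{\mathbb R}+ix)$ and $e^{i\theta'}(V_{\mathbb R}+iwx')$ meet transversally in one point $Z$. Let $z$ be its lift on the first leaf. As $t$ decreases from $\theta$ to $\theta'$, the vector $\operatorname{Im}(e^{-it}Z)$ moves from $x$ to $wx'$ along a segment, up to positive scale. Meanwhile every $\alpha(e^{-it}Z)$ turns counterclockwise. This path therefore represents $\mathbf w$. So $z$ lies on the $w$-translate of the second leaf exactly when $q\mathbf w=q'$. ∎

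### Counting polygons

We compute with the given complex structure on $B$, extended to $\widehat B$ so as to be cylindrical at infinity. The integrated maximum principle [AS, Lemma 7.2] keeps polygons in $B$. All the polygons found below are regular, so they compute the $A_\infty$-products. We need two observations.

**(P1)** *For large $R$, the polygons have boundary on the unmodified leaves.* Lift a polygon to $V$ on a branched cover of degree $|W|$, and compose with $\Theta$. By Stokes' theorem, the Euclidean area of this curve is determined by the corners, independently of $R$. Inside the ball of radius $R$, its boundary lies on a fixed finite set of affine Lagrangians, which are pairwise parallel or transverse. Monotonicity bounds its distance from the corners independently of $R$.

**(P2)** *Polygons with the same corners have the same intersection number with the discriminant.* The planes are contractible and avoid the discriminant, so the boundary loops are homotopic in its complement. All local intersection numbers are positive.

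**Lemma 7.2.** *Let $p=p_\xi$, and let $u_0<u_1<u_2$ in $W$. The composite of nonzero morphisms $L_{p\mathbf u_0}\to L_{p\mathbf u_1}\to L_{p\mathbf u_2}$ is nonzero.*

*Proof.* The three morphism spaces are one-dimensional, by (5.1) and Lemmas 6.1 and 7.1. Use the leaves of the chambers $\Sigma_p(u_jC)$, with $x_j\in u_jC$ and $\theta_0>\theta_1>\theta_2$.

In each real linear coordinate, their images under $\Theta$ are three lines in $\mathbb C$ with directions $\theta_j$. These lines bound a translate of a real multiple of one fixed triangle. So the three affine Lagrangians bound a holomorphic triangle in $V$ whose image is the convex hull of its corners. Because the angles decrease, it is oriented as required for the product, as in the composition of continuation elements.

For a positive root $\alpha$, the projection of this triangle is bounded by the lines $\operatorname{Im}(e^{-i\theta_j}Z)=\alpha(x_j)$. The middle functional is a positive combination of the outer two. So the projection contains $0$ only if the signs of $\alpha(x_0),\alpha(x_1),\alpha(x_2)$ alternate. They do not, since $u_0<u_1<u_2$.

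The triangle therefore lies in $V^{\rm reg}$ and lifts through $\Theta$. By the proof of Lemma 7.1, the sides of the lift lie on our three leaves. This gives a triangle in $Y$ that misses the discriminant.

By (P2), every triangle with these corners misses the discriminant, and so lifts to $V$. After composing with $\Theta$, the difference of two such triangles has boundary on the linear Lagrangians $e^{i\theta_j}V_{\mathbb R}$. It has zero area, so it vanishes. Hence the triangle is unique.

Its linearized operator is the sum of $n$ copies of that of an embedded planar triangle. It is therefore regular [S, §13], and the count is $\pm1$. ∎

**Lemma 7.3.** *Let $q_j=q_0\mathbf s^j$ be a 3-cycle. Suppose that*
$$\mathsf n(q_0,q_1)=\mathsf n(q_1,q_2)=\mathsf n(q_2,q_0)=\mathsf n(q_0,q_0)=1,\qquad \mathsf n(q_0,q_2)=\mathsf n(q_1,q_0)=0.$$
*Then, up to shifts, $L_{q_0}$ is a summand of the cone of $L_{q_1}\to L_{q_2}$.*

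*Proof.* Choose a point $z$ in the common thick panel, and put $x=\Theta(z)$. Fix $\theta_0>\theta_1>\theta_2>\theta_3$ and a small $\varepsilon>0$. For $0\le j\le3$, let $L_j$ be the plane of $q_j$ with parameters $(\sin\theta_j\,x+\varepsilon\alpha_s,\theta_j)$. We show that there is exactly one quadrilateral on $L_0,L_1,L_2,L_3$, and that it is regular.

Near $r_\pi z$, Lemma 2.1(4) writes $\Theta$ as $(v,u)\mapsto(v,u^3)$. So $Y$ is locally the product of the mirror $V^s$ and the $u^2$-plane, which is a flat cone of angle $3\pi$. In this chart $L_j$ is the product of an affine Lagrangian through $-x\in V^s$ and a straight line on the cone. The line is tangent to the circle of radius $\varepsilon$ at the angle $\theta_j+j\pi$, up to a common constant.

The gaps between consecutive tangency points are $\pi-(\theta_j-\theta_{j+1})$ for $j=0,1,2$, and $\theta_0-\theta_3$. All four lie in $(0,\pi)$. So the lines bound a convex quadrilateral around the apex. Its product with the constant map $-x$ is a holomorphic quadrilateral that meets the discriminant once.

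The planar factor is rigid and regular [S, §13]. In each constant direction the linearized operator has index 0, as one sees by gluing two triangles. It is injective by the zero area argument. So our quadrilateral is regular.

By (P2), any quadrilateral with these corners meets the discriminant once, transversally. Its branched double cover lifts $s$-equivariantly to $V$, with boundary on the same leaves as the model. Compose the lift with $\Theta$. The $V^s$-component descends to the disc and has boundary on affine Lagrangians through $-x$. It has zero area, so it is constant. The $\alpha_s$-component has boundary on lines of fixed directions at distance $\varepsilon$ from $0$. It omits their unbounded complementary regions, so it is $O(\varepsilon)$. The quadrilateral therefore stays in our chart, where it is unique by the argument principle and the Riemann mapping theorem.

Let $g_j$ generate $CF(L_j,L_{j+1})$. The complexes $CF(L_0,L_2)$ and $CF(L_1,L_3)$ vanish. So, with suitable shifts, $g_0$ and $g_2$ define closed morphisms
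$$L_0\to\operatorname{Cone}(g_1)\to L_3.$$
Their composite is $\pm\mu^3(g_2,g_1,g_0)$, which we have shown generates $CF(L_0,L_3)$. By Lemma 6.1 this space is $\operatorname{End}^*(L_{q_0})=k$. So the composite is invertible. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.1.* The existence of $f$ is Lemma 2.1(3), and Section 6 shows that its choice is immaterial. Choose $\xi$ with $c(\xi)=c$. Let $\mathcal A_\xi$ be the thick subcategory generated by the objects $L_{p_\xi\mathbf u}$, $u\in W$. By Proposition 4.2, the sortable $u$ suffice.

**Step 1: the endomorphism algebra.** Let $u,v$ be sortable. By (5.1) and Lemmas 6.1 and 7.1, the total morphism space from $L_{p_\xi\mathbf u}$ to $L_{p_\xi\mathbf v}$ is one-dimensional if $u\le v$, and zero otherwise.

Choose the shifts so that generators $g_{eu}$ have degree 0, with $g_{ee}=\mathrm{id}$. By Lemma 7.2, for $u\le v$ there is a unique generator $g_{uv}$ with $g_{uv}g_{eu}=g_{ev}$. It has degree 0, and associativity gives $g_{vw}g_{uv}=g_{uw}$.

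The endomorphism algebra is thus the incidence algebra of $\operatorname{Camb}_c$. It is concentrated in degree 0, hence formal, and it has finite global dimension. So $\mathcal A_\xi\simeq D^b(k\operatorname{Camb}_c)$. The choice between left and right modules is immaterial, because $\operatorname{Camb}_c^{\rm op}\cong\operatorname{Camb}_{c^{-1}}$ and $c$ is arbitrary.

**Step 2: invariance under the Serre functor.** Let $s$ be a source of $\xi$, and put $\eta=\xi^s$. We show that $\mathcal A_\eta\subset\mathcal A_\xi$.

If $su>u$, then $p_\eta\mathbf u=p_\xi\mathbf s\mathbf u$ lies in the apartment of $p_\xi$. This accounts for the cones of the $c(\eta)$-fan in $\{\alpha_s\ge0\}$. By (4.1), each remaining cone has a facet in $\alpha_s^\perp$. It therefore contains the chamber of an element $su=ut>u$ with $t\in S$. Put
$$q_1=p_\xi\mathbf u,\qquad q_2=q_1\mathbf t=p_\eta\mathbf u,\qquad q_0=q_2\mathbf t=p_\eta\mathbf s\mathbf u.$$
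These form a 3-cycle. Applying (5.1) in both apartments gives
$$\mathsf n(q_j,q_j)=\mathsf n(q_1,q_2)=\mathsf n(q_2,q_0)=1,\qquad \mathsf n(q_0,q_2)=0.$$

For fixed $q$, let $e_j$ count the $w$ with $wt>w$ and $q\mathbf w=q_j$. Then $\mathsf n(q,q_j)=e_j+e_{j-1}$, with indices modulo 3. For $q=q_0$ this forces $(e_0,e_1,e_2)=(1,0,0)$, so $\mathsf n(q_0,q_1)=1$. For $q=q_1$ we have $e_1\ge1$, which forces $(e_0,e_1,e_2)=(0,1,0)$, so $\mathsf n(q_1,q_0)=0$. Lemma 7.3 now gives $L_{q_0}\in\mathcal A_\xi$, as required.

Iterating gives $\mathcal A_{\sigma\xi}\subset\mathcal A_\xi$. By (7.1), $\mathbb S\mathcal A_\xi=\mathcal A_{\sigma\xi}$. Since $\mathbf w_0$ permutes the finite set $\mathcal P$, we conclude that $\mathbb S\mathcal A_\xi=\mathcal A_\xi$.

**Step 3: generation.** The subcategory $\mathcal A_\xi$ is admissible, since it is generated by an exceptional collection. By Step 2 its left and right orthogonals agree, so
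$$\operatorname{FS}(Y,f)=\mathcal A_\xi\oplus\mathcal A_\xi^\perp.$$
The Grothendieck groups of $\operatorname{FS}(Y,f)$ and $\mathcal A_\xi$ are both free of rank $\operatorname{Cat}(W)$. Hence $K_0(\mathcal A_\xi^\perp)=0$. Each thimble is indecomposable and has nonzero class, so it lies in $\mathcal A_\xi$. The thimbles generate, so $\mathcal A_\xi=\operatorname{FS}(Y,f)$. ∎

*Proof of Corollary 1.2.* (1) The thimbles identify $K_0$ with $H_n(B,M)$. By Picard–Lefschetz theory, the Serre functor acts there as $(-1)^n$ times the monodromy, up to inversion. The Jacobian algebra of $f$ has Hilbert series $\sum m_jq^j$. For a weighted homogeneous singularity, a basis element of degree $j$ contributes the monodromy eigenvalue $\zeta^{j+\sum d_i}$. Since $\sum d_i=N+n$ and $(-1)^n=\zeta^{-2N-n}$, the Serre eigenvalues are the $\zeta^{j-N}$. This multiset is invariant under inversion, because $m_j=m_{2N-j}$.

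(2) In type $B_n$, the squares $y_i=z_i^2$ identify $V/W$ with $\operatorname{Sym}^n\mathbb C$, and we may take $f=\sum_iy_i^{2n+1}$. By [D] and [Got], its Fukaya–Seidel category is the derived category of the lattice of order ideals of the $n\times n$ square. Theorem 1.1 completes the proof. ∎
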